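\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\sH}{\mathsf H}
\newcommand{\se}{\mathsf e}
\newcommand{\sF}{\mathsf F}
\newcommand{\sR}{\mathsf R}
\newcommand{\sd}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
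\newcommand{\ra}{\rangle}

\title{Global existence and scattering near uniform stratification for the two-dimensional inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the uniformly stratified state of rest is nonlinearly stable for all time under the two-dimensional primitive equations in an infinite channel, with no viscosity, diffusion or rotation. Every small, localized, wall-symmetric perturbation in a sufficiently high Sobolev space generates a unique global solution. The solution stays small and converges, at any prescribed polynomial rate, to a superposition of infinitely many linear internal waves. The linear flow has no dispersive decay, and the nonlinearity loses a horizontal derivative. We remove the loss by a half-order derivative along particle trajectories, which symmetrizes the linearized system. We replace dispersion by a local energy estimate near separated travelling waves, each of which is an exact nonlinear solution. Neither uniform stratification nor horizontal localization can be dropped.

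\medskip
\noindent\textbf{AMS (2020) subject classification:} 35Q86, 35B35, 35B40, 35L60, 76B55, 76B70.
\end{abstract}

\section{Introduction}

Whether a stably stratified fluid remains smooth and close to rest after a small disturbance is a central question of geophysical fluid dynamics. For flows that are much wider than they are deep, the standard model is the system of primitive equations, whose mathematical study goes back to Lions, Temam, and Wang \cite{LTW}. Dissipation makes a global theory possible. Cao and Titi proved global regularity with viscosity and diffusion \cite{CT}, and Luo and Wang recently obtained global stability in two dimensions with viscosity but no thermal diffusion \cite{LW}.

The inviscid theory is local in time. Solutions exist for analytic data \cite{KTVZ} and, for homogeneous fluids, for Sobolev data with convex velocity profiles \cite{Br,MW}. Fast rotation lengthens the analytic lifespan of well-prepared data \cite{GILT}. In general the problem is ill-posed in Sobolev spaces \cite{Re,HKN}, and smooth solutions can blow up \cite{CINT,Wo,CIL,CIQ}. Stable stratification excludes growing modes when the Richardson number is at least $\frac14$ \cite{Mi,Ho}; see \cite{Ch} for unsteady hydrostatic flows. When this condition fails, ill-posedness can persist, as shown by Bianchini, Coti Zelati, and Ertzbischoff \cite{BCE}. The available Sobolev results for stratified flows keep either a thickness diffusivity \cite{BD} or the nonhydrostatic pressure \cite{DLS,Fr}. For the inviscid hydrostatic system, even local well-posedness is listed as an open problem in \cite{BD,BCE}.

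For the nonhydrostatic Boussinesq system, long-time stability of the rest state comes from the dispersion of internal waves \cite{EW,JW}. Hydrostatic internal waves do not disperse: the vertical mode $m$ is translated rigidly with speed $1/m$. Luo and Du \cite{LD} examined the quadratic interactions of these waves on a torus. They showed that the second Picard iterate at the rest state loses a full derivative, which rules out the usual iteration schemes. They also found that the nonlinearity vanishes on certain Fourier supports, and obtained explicit global solutions there.

This raises the question of what happens to a general small perturbation. We answer it for localized perturbations in an infinite channel. In units where the depth is $\pi$ and the constant Brunt--V\"ais\"al\"a frequency is $1$, the system of \cite{LD} reads
\begin{equation}\label{PE}
\left\{\begin{aligned}
&\p_tv+v\p_xv+w\p_zv+\p_xp=0,\\
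&\p_zp=\theta,\\
&\p_t\theta+v\p_x\theta+w\p_z\theta+w=0,\\
&\p_xv+\p_zw=0,
\end{aligned}\right.
\qquad (x,z)\in\R\times(0,\pi),
\end{equation}
with $w=0$ on the walls. Here $(v,w)$ is the velocity, $p$ is the pressure perturbation, and $z+\theta$ is the total buoyancy. We work in the usual wall-symmetric class, in which $v,p$ extend evenly and $\theta,w$ extend oddly to $2\pi$-periodic functions of $z$.

Our main result, Theorem~\ref{thm:main}, states that every small localized Sobolev perturbation generates a unique global solution, which scatters to a linear solution. To our knowledge, this is the first global existence theorem for an open set of data for the inviscid primitive equations, in any regularity class. Proposition~\ref{prop:shock} shows that the conclusion fails for some stratifications arbitrarily close to the uniform one, and for horizontally periodic data.

The mechanism is a cancellation that is special to uniform stratification and is classical in Long's model \cite{Lo}. For every profile $f$ and every $m\in\mathbb Z\setminus\{0\}$,
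\begin{equation}\label{wave}
(\theta,v)=f(x-t/m)\,(-\sin mz,\cos mz)
\end{equation}
solves both \eqref{PE} and its linearization. For strictly hyperbolic systems with finitely many unknowns, this property is called weak linear degeneracy. Building on John's wave decomposition \cite{Jo}, Li, Zhou, and Kong showed that it gives global small solutions \cite{LZK}, and Kong and Yang proved convergence to travelling waves \cite{KY}. Those arguments do not apply here. There are infinitely many speeds, and they accumulate at zero. An arbitrarily small shear turns the slow ones into continuous spectrum, with critical layers. There is then no decomposition into characteristic families, and the usual energy estimate loses a derivative.

We deal with the derivative loss first. Howard's proof of the $\frac14$ criterion \cite{Ho} divides a normal mode by the square root of its Doppler-shifted phase speed. Related half-order weights symmetrize the equations near Couette flow \cite{BBCD}. We use a time-dependent version of this idea, the operator $(1+D)^{-1/2}$, where $D$ is the material derivative. It converts the linearization at any small unsteady state into a symmetric hyperbolic system with bounded errors (Proposition~\ref{prop:sym}).

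A second difficulty is that these errors do not decay. They are carried by the travelling waves, and Gronwall's inequality would only reach times of order $\eps^{-1}$. We use an operator-valued form of Alinhac's ghost weight \cite{Al} to show that everything except the mode $m$ crosses the $m$-th wave with finite total effect (Proposition~\ref{prop:LE}). The remaining component is controlled by \eqref{wave}. Finally, the waves never all separate. We therefore argue by induction on intervals $[T,T^{3/2}]$. On each interval the solution is compared with an exact solution made of finitely many disjoint waves. At the end of the interval, the outgoing radiation is absorbed into a longer train of waves.

Section~\ref{sec:2} introduces isopycnal variables and states the results. Section~\ref{sec:3} contains the symmetrization, a local theory for small data, and the local energy estimate. Section~\ref{sec:4} proves the main theorem, and Section~\ref{sec:5} proves Proposition~\ref{prop:shock}.

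\section{Preliminaries and main results}\label{sec:2}

\subsection{Preliminaries}

Let $\T=\R/2\pi\mathbb Z$. A bar denotes the vertical mean, $\cP f=f-\bar f$, and $\p_r^{-1}$ is the primitive with zero mean. Let $\sH^s$ be the space of pairs in $H^s(\T)^2$ whose first component is odd and whose second component is even with zero mean. Its norm is $|\cdot|_s$. We write $\sH=\sH^0$, with the inner product $\la\cdot,\cdot\ra$ of the normalized measure. Let $X^s$ be the space of pairs in $H^s(\R\times\T)^2$ with the same constraints. Incompressibility and decay force $\bar v=0$, so $X^s$ is the phase space for $(\theta,v)$.

If $|\p_z\theta|<1$, the buoyancy $r=z+\theta$ can serve as vertical coordinate. Write $z=r+\eta(t,x,r)$, and set
\[
h=1+\eta_r,\qquad u(t,x,r)=v(t,x,z),\qquad q=\cP u,\qquad D=\p_t+u\p_x .
\]
With $M=p+\eta^2/2$, the chain rule turns \eqref{PE} into
\begin{equation}\label{iso}
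D\eta_r+hu_x=0,\qquad Du+M_x=0,\qquad M_r=-\eta,\qquad \overline{hu}=0 .
\end{equation}
The last condition says that $u=q-\overline{\eta_rq}$. Hence $U=(\eta,q)$ solves a conservation law with polynomial flux,
\begin{equation}\label{CL}
\p_tU+\p_x\cF(U)=0,\qquad \cF(U)=\bigl(\p_r^{-1}(hu),\ \tfrac12\cP u^2-\p_r^{-1}\eta\bigr).
\end{equation}
For small states, this change of variables is reversible and preserves the size of Sobolev norms. It is Lipschitz in $H^s$ on small balls of $H^{s+1}$, for $s\ge3$.

Let $A(U)=d\cF(U)$ and $L_UW=\p_tW+\p_x(A(U)W)$. For $W=(\dot\eta,\dot q)$,
\begin{equation}\label{A}
\begin{gathered}
A(U)W=\bigl(u\dot\eta+\sigma,\ \cP(u\dot u)-\p_r^{-1}\dot\eta\bigr),\\
\dot u=\dot q-\overline{\eta_r\dot q}+\overline{u_r\dot\eta},\qquad \sigma=\p_r^{-1}(h\dot u-u_r\dot\eta).
\end{gathered}
\end{equation}
The operator $A_0=A(0)$ is self-adjoint on $\sH$. Its orthonormal eigenbasis, eigenvalues and moving coordinates are
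\[
e_m=(\sin mr,\cos mr),\qquad c_m=1/m,\qquad y_m=x-c_mt,\qquad m\in\mathbb Z\setminus\{0\}.
\]

With $\cH(U)=\frac12\overline{hu^2+\eta^2}$, one has $\nabla\cH=(\eta-uu_r,hu)$ and $\cF=A_0\nabla\cH$. Consequently,
\begin{equation}\label{ham}
A(U)A_0=A_0A(U)^*,\qquad \p_t\cH+\tfrac12\p_x\la A_0\nabla\cH,\nabla\cH\ra=0 ,
\end{equation}
the second identity holding for solutions. As long as $U$ is small in $C^1$, the energy flux is at most $2\cH$ in absolute value. Thus, for $N\ge0$ and $t\ge0$,
\begin{equation}\label{cone}
\bigl\|\la(|x|-2t)_+\ra^NU(t)\bigr\|_{L^2}\lesssim\|\la x\ra^NU(0)\|_{L^2}.
\end{equation}

In the new variables, the wave \eqref{wave} is $\Phi_m(f(y_m))$, where
\begin{equation}\label{Phi}
\Phi_m(f)=\bigl(f\sin mz,\ \cP(f\cos mz)\bigr),\qquad z-f\sin mz=r,\qquad |mf|<\tfrac12 .
\end{equation}
Note that $\Phi_m(f)(r)=m^{-1}\Phi_1(mf)(mr)$ and $\Phi_m'(0)=e_m$. For this state, $h(u-c_m)=-c_m$ and $(u-c_m)u_r=\eta$. These identities give
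\begin{equation}\label{degenerate}
\cF(\Phi_m(f))=c_m\Phi_m(f),\qquad A(\Phi_m(f))\Phi_m'(f)=c_m\Phi_m'(f).
\end{equation}

Let $\fS$ be the Banach algebra of operators on $\sH$ of the form
\[
(\eta,q)\longmapsto(b\eta,\cP(bq))+B(\eta,q),
\]
where $b\in H^2(\T)$ is even and $B:\sH\to\sH^1$ is bounded. Its norm is equivalent to $\|b\|_{H^2}+\|B\|_{\sH\to\sH^1}$. By \eqref{A}, $A$ is a polynomial map from $\sH^2$ into $\fS$, and also into the bounded operators on $\sH^2$.

Fix $m$. A family $\Gamma(U)$ of multilinear maps on $\sH^2$, with values in $\sH^2$, is called \emph{regular} if the following holds for every $k\ge0$. The multilinear map $d^k\Gamma(U)$ has norm $O(|m|^{C(k+1)})$. As a function of any one argument, the others being in the unit ball of $\sH^2$, it belongs to $\fS$ with the same bound. Scalar families are included by multiplying them by $e_m$. Here and below, \emph{an exponent $C$ is an absolute constant}, which may change from line to line.

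\begin{lemma}\label{lem:spec}
There is $\kappa_0>0$ such that, for $|U|_2<\kappa_0|m|^{-3}$, the operator $A(U)$ has a simple real eigenvalue $\lambda_m(U)$ with spectral projection $P_m(U)=\se_m(U)\ell_m(U)$. The maps $\lambda_m,\se_m,\ell_m$ are regular, and equal $c_m,e_m,\la e_m,\cdot\ra$ at $U=0$. On the curve $\Phi_m$, we have $\lambda_m=c_m$ and $\se_m$ is tangent to the curve.
\end{lemma}

\begin{proof}
On the circle $|\zeta-c_m|=(4m^2)^{-1}$, the resolvent
\[
(\zeta-A_0)^{-1}=\zeta^{-1}\bigl(1+A_0(\zeta-A_0)^{-1}\bigr)
\]
has norm $O(|m|^3)$ in $\fS$ and on $\sH^2$. A Neumann series gives the same bound for $(\zeta-A(U))^{-1}$. Let $P_m$ be the Riesz projection, and set
\[
\se_m=P_me_m,\qquad \ell_m=\la e_m,P_m\,\cdot\ra/\la e_m,\se_m\ra,\qquad \lambda_m=\ell_mA\se_m .
\]
A derivative of order $k$ of the resolvent is a sum of products of at most $k+1$ resolvents and of derivatives of $A$. Since $d^2\cF$ and $d^3\cF$ are symmetric, any chosen argument can be moved to the last slot. It is then acted on by a product of elements of $\fS$. This proves regularity. The last assertion is \eqref{degenerate}.
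\end{proof}

\subsection{Main results}

\begin{theorem}[Global existence and scattering]\label{thm:main}
For every integer $s\ge20$ there exist $N\in\mathbb N$ and $\eps_*,C_*>0$ with the following property. Let $(\theta_0,v_0)\in X^N$ satisfy
\[
\eps_0:=\|(\theta_0,v_0)\|_{H^N}+\|\la x\ra^N(\theta_0,v_0)\|_{L^2}\le\eps_* .
\]
\begin{enumerate}[(i)]
\item System \eqref{PE} has a unique solution $(\theta,v)\in C(\R;X^s)$ with these data, and
\[
\sup_{t\in\R}\|(\theta,v)(t)\|_{H^s}\le C_*\eps_0 .
\]
If the data belong to $H^\infty$, so does the solution at every time.
\item There are profiles $a_m^\pm$ with $\sum_{m\neq0}|m|^s\|a_m^\pm\|_{H^s(\R)}\le C_*\eps_0$ such that, for $\pm t\ge0$,
\[
\Bigl\|(\theta,v)(t)-\sum_{m\ne0}a_m^\pm(x-t/m)\,(-\sin mz,\cos mz)\Bigr\|_{H^s}\le C_*\eps_0\la t\ra^{-s}.
\]
\end{enumerate}
\end{theorem}

In particular, the stratification remains strict for all time. The next statement shows the role of the hypotheses. It uses simple waves, which were studied for this system by Ostrovsky and Helfrich \cite{OH}.

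\begin{proposition}\label{prop:shock}
In each of the following classes there are data whose smooth solution satisfies $\|\p_xv(t)\|_{L^\infty}\to\infty$ in finite time.
\begin{enumerate}[(i)]
\item Arbitrarily small, smooth, compactly supported perturbations of the stably stratified rest state $U=(\kappa\sin r,0)$, for any small $\kappa\ne0$.
\item Arbitrarily small analytic perturbations of $U=0$ with any given period in $x$.
\end{enumerate}
\end{proposition}

\begin{remark}
The integer $N$ produced by the proof is large, and we have not tried to reduce it. Some loss of regularity is built into the method. We do not treat data that violate the wall symmetry.
\end{remark}

\section{Half-order symmetrization and linear estimates}\label{sec:3}

A \emph{weight} is a smooth function $\mu(t,x)>0$ with $|\p^\alpha\mu|\lesssim\mu$ and $\mu(Z)\lesssim e^{|Z-Z'|/1000}\mu(Z')$. We use the same word for the few products and quotients of weights that occur. In this section $U$ is a given background, not necessarily a solution, such that
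\begin{equation}\label{bg}
|\p_{t,x,r}^\alpha U|\lesssim\eps\rho^2\qquad(|\alpha|\le10),
\end{equation}
where $\eps$ is small and $\rho$ is a bounded weight.

We work on $t<\tau$, with functions that vanish for $t\le t_0$. Let $\|\cdot\|_\sigma$ be the norm of the restriction to $t<\tau$ of $H^\sigma(\R^2_{t,x};L^2(\T))$, and let $\|\cdot\|=\|\cdot\|_0$. All operators below are causal. Hence \eqref{bg} is needed only on $[t_0-1,\tau]$, outside of which $U$ may be extended by reflection and cutoff. Constants do not depend on $\tau$.

We use Lions' inequality
\begin{equation}\label{lions}
\|g\|\lesssim\|g\|_{-1}+\|\p_tg\|_{-1}+\|\p_xg\|_{-1}.
\end{equation}
Applied to $g=\la\p_x\ra^{-1}(\mu W)$, it gives
\begin{equation}\label{lions2}
\|\mu W\|_{L^2_tH^{-1}_xL^2_r}\lesssim\|\mu W\|_{-1}+\|\mu L_UW\|_{-1}.
\end{equation}

\subsection{Half-order derivatives along trajectories}

Let $\mathsf x_s(t,x,r)$ be the position at time $t-s$ of the integral curve of $D$ through $(t,x,r)$. Put $f_s=f(t-s,\mathsf x_s,r)$. The operator $\Lambda=(1+D)^{1/2}$ and its inverse are
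\[
\Lambda f=f+\frac1{2\sqrt\pi}\int_0^\infty s^{-3/2}e^{-s}(f-f_s)\,ds,\qquad
\Lambda^{-1}f=\frac1{\sqrt\pi}\int_0^\infty s^{-1/2}e^{-s}f_s\,ds .
\]
They commute with $D$ and preserve parity in $r$. Let $\Lambda_0=(1+\p_t)^{1/2}$.

Write $\mathsf V[k]f=\int_0^\infty e^{-s}k(s,t,x,r)f_s\,ds$. The letter $E$ denotes any operator $\mathsf V[k]$ whose kernel is $O(\eps\rho^2e^{s/4})$, together with the derivatives in $(s,t,x)$ that are used (at most three). The letter $E_0$ denotes the sum of such an operator and a multiplication by $O(\eps\rho^2)$. The derivatives of $\mathsf x_s$ grow at most like $e^{s/100}$. Therefore $\|\mu E_0f\|\lesssim\eps\|\mu\rho^2f\|$, and the compositions below remain in these classes. Integration by parts in $s$ and the chain rule give
\begin{equation}\label{rules}
\begin{gathered}
\mathsf V[k]D=k|_{s=0}+\mathsf V[\p_sk-k],\qquad D\mathsf V[k]=\mathsf V[k]D+\mathsf V[Dk],\\
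\mathsf V[k]\p_x=\p_x\mathsf V[k/\p_x\mathsf x_s]-\mathsf V[\p_x(k/\p_x\mathsf x_s)].
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:half}
\begin{enumerate}[(i)]
\item For $\sigma\in\{0,-\frac12\}$,
\[
\|\mu(\Lambda-\Lambda_0)f\|_\sigma\lesssim\eps^{1/2}\|\mu\rho f\|_{\sigma+1/2},\qquad \|\mu\Lambda f\|_\sigma\lesssim\|\mu f\|_{\sigma+1/2}.
\]
\item For $b\in\{h,u_r,u_x\}$, we have $\Lambda^{-1}b\Lambda=b+E$. Moreover,
\[
\Lambda^{-1}\p_x\Lambda=(1+E)\p_x,\qquad \p_x\Lambda^{-1}=(1+E)\Lambda^{-1}\p_x,\qquad \Lambda^{-1}\p_r\Lambda=\p_r+E_*\p_x,
\]
where $E_*$ is of type $E$ and its kernel equals $\frac12u_r$ at $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut $f$ off to a unit square in $(t,x)$, and let $\delta$ be the size of $\eps\rho^2$ there. For $\sigma=\pm1$, the difference $f_s-f(t-s,x,r)$ has $H^\sigma$ norm at most a constant times
\[
e^{s/4}\min\bigl(\|f\|_\sigma,\ \delta s\|f\|_{\sigma+1}\bigr).
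\]
On frequencies of size $2^j$, we use $\int_0^\infty s^{-3/2}\min(1,\delta s2^j)\,ds\lesssim(\delta2^j)^{1/2}$. Thus $\Lambda-\Lambda_0$, composed with the cutoff, maps $B^{\sigma+1/2}_{2,1}$ to $H^\sigma$ with norm $O(\delta^{1/2})$. Real interpolation between $\sigma=\pm1$ gives the same bound from $H^{\sigma+1/2}$ to $H^\sigma$ for $|\sigma|<1$. The factor $e^{-s}$ makes the output decay exponentially away from the square, so the weighted pieces can be summed. The second bound follows from the first and the corresponding bound for $\Lambda_0$.

(ii) Let $d\mathsf m=\pi^{-1}(\vartheta(1-\vartheta))^{-1/2}d\vartheta$ on $(0,1)$. This probability measure has mean $\frac12$. For any function $b$, composing the kernels gives $\Lambda^{-1}b\Lambda^{-1}=\mathsf V[\int b_{\vartheta s}\,d\mathsf m]$. We multiply on the right by $1+D$ and use \eqref{rules}:
\begin{equation}\label{conj}
\Lambda^{-1}b\Lambda=b-\mathsf V\Bigl[\int_0^1\vartheta\,(Db)_{\vartheta s}\,d\mathsf m\Bigr].
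\end{equation}
This proves the first claim.

In Lagrangian coordinates $x=\mathsf X(t,a,r)$, the operator $\Lambda$ is a convolution in $t$. The Eulerian derivatives become $\p_x=\mathsf j\p_a$ and $\p_r-\mathsf k\p_a$, where $\mathsf j=1/\mathsf X_a$ and $\mathsf k=\mathsf X_r/\mathsf X_a$. These satisfy $D\mathsf j=-u_x\mathsf j$ and $D\mathsf k=u_r\mathsf j$. Apply \eqref{conj} to $\mathsf j$, $1/\mathsf j$ and $\mathsf k$, and replace $\p_a$ by $\mathsf j^{-1}\p_x$. For instance,
\[
E_*=\mathsf V\Bigl[\int_0^1\vartheta\,(u_r)_{\vartheta s}\,\frac{\mathsf j_{\vartheta s}}{\mathsf j_s}\,d\mathsf m\Bigr].
\]
Only ratios of values of $\mathsf j$ on one trajectory occur. They are exponentials of integrals of $u_x$ over at most $s$ units of time, so the kernels have the required bounds.
\end{proof}

Solutions and source terms will be measured in the norm
\[
\|F\|_{\cN(\mu)}=\inf_{F=F'+F''}\Bigl(\|\mu\Lambda^{-1}F'\|+\|\mu F''\|_{-1/2}+\|\mu\p_rF''\|_{-1/2}\Bigr).
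\]
By Lemma~\ref{lem:half},
\begin{equation}\label{sandwich}
\|\mu F\|_{-1/2}\lesssim\|F\|_{\cN(\mu)}\lesssim\|\mu F\| .
\end{equation}
If $\nu$ is a weight and $\|\p_{t,x}^\alpha B\|_{\fS}\le\nu$ for $|\alpha|\le2$, then
\begin{equation}\label{module}
\|BF\|_{\cN(\mu)}\lesssim\|F\|_{\cN(\mu\nu)} .
\end{equation}
Indeed, the multiplication part of $B$ acts on $F'$ by \eqref{conj}, and it acts on $F''$ directly. The smoothing part sends all of $F$ into the second summand, by \eqref{sandwich}.

\subsection{Symmetrization}

\begin{proposition}\label{prop:sym}
There are self-adjoint operators $\cA(t,x)$ on $\sH$, depending only on $U$, with
\[
\|\cA-A_0\|+\|\p_{t,x}\cA\|\lesssim\eps\rho^2
\]
and with the following property. Let $\mu W\in L^2$ and $L_UW=F\in\cN(\mu)$. Then there are $V,\sR$, vanishing for $t\le t_0-1$, such that
\begin{equation}\label{Veq}
\p_tV+\cA\p_xV=\sR .
\end{equation}
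For every weight $\nu\lesssim\mu$, with $\sF_\nu=\sup(\nu/\mu)\,\|F\|_{\cN(\mu)}$, they satisfy
\begin{align}
\|\nu\sR\|&\lesssim\eps\|\nu\rho^2V\|+\sF_\nu,\label{Va}\\
\|W\|_{\cN(\nu)}&\lesssim\|\nu V\|+\sF_\nu,\label{Vb}\\
\|\nu(W-\Lambda_0V)\|_{-1/2}&\lesssim\eps^{1/2}\|\nu\rho V\|+\sF_\nu.\label{Vc}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: the source.} By \eqref{A}, the triple $(\dot\eta,\dot u,\sigma)$ satisfies
\begin{equation}\label{lin}
D\dot\eta+\sigma_x=g_1,\qquad \sigma_r=h\dot u-u_r\dot\eta,\qquad \p_r(D\dot u-g_2)=\dot\eta_x,
\end{equation}
with $g=(g_1,g_2)=F-u_x(\dot\eta,\dot u)$. Choose a nearly optimal splitting $F=F'+F''$ with the parity of $F$. An element of $H^{-1/2}(\R^2)$ is the sum of an $H^{1/2}$ function and first derivatives of $H^{1/2}$ functions. Hence
\[
F''=\p_xH+DH'+H'',
\]
where $\mu H,\mu H',\mu H''$ are bounded in $H^{1/2}_{t,x}H^1_r$ by $\|F\|_{\cN(\mu)}$. After a cutoff in time, all these functions vanish for $t\le t_0-1$. With $H=(H_1,H_2)$, set
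\[
\sigma_\flat=H_1,\qquad\eta_\flat=-\p_rH_2,\qquad u_\flat=(\p_r\sigma_\flat+u_r\eta_\flat)/h .
\]
Then $(\dot\eta-\eta_\flat,\dot u-u_\flat,\sigma-\sigma_\flat)$ solves \eqref{lin} with
\[
g=F'+DH'+H''-D(\eta_\flat,u_\flat)-u_x(\dot\eta,\dot u).
\]
Let $(\xi,\beta,\phi)$ be the image of this triple under $\Lambda^{-1}$, and let $\tilde g=\Lambda^{-1}g$. Since $\Lambda^{-1}D=\Lambda-\Lambda^{-1}$, Lemma~\ref{lem:half} gives
\begin{equation}\label{gt}
\|\nu\tilde g\|+\|\nu(\eta_\flat,u_\flat)\|_{1/2}\lesssim\eps\|\nu\rho^2(\xi,\beta)\|+\sF_\nu .
\end{equation}

\emph{Step 2: conjugation.} Below, $E(\cdot)$ and $E_0(\cdot)$ denote sums of operators of these types applied to $\xi,\beta,\tilde g$. The first equation of \eqref{lin} gives $\phi_x=(1+E)(\tilde g_1-D\xi)$. By \eqref{rules},
\begin{equation}\label{h1}
D\xi+\phi_x=\tilde g_1+E_0(\cdot),\qquad E_*\phi_x=-\tfrac12u_r\xi+E(\cdot).
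\end{equation}
The second equation becomes $\phi_r+E_*\phi_x=h\beta-u_r\xi+E(\cdot)$, that is,
\begin{equation}\label{h2}
\phi_r=h\beta-\tfrac12u_r\xi+E(\cdot).
\end{equation}
The third becomes $(\p_r+E_*\p_x)(D\beta-\tilde g_2)=(1+E)\xi_x$. We move every $\p_x$ to the left by \eqref{rules}. This does not change the value of a kernel at $s=0$, so
\begin{equation}\label{h3}
\p_rD\beta+\p_x\bigl(\tfrac12u_r\beta-\xi+E(\cdot)\bigr)=\p_r\tilde g_2+E_0(\cdot).
\end{equation}

Since $h-u_r^2/4>0$, we can define $(\xi_0,\beta_0)$ pointwise by requiring that $h\beta_0-\frac12u_r\xi_0$ equal the right side of \eqref{h2}, and that $\frac12u_r\beta_0-\xi_0$ equal the bracket in \eqref{h3}. Then $(\xi_0,\beta_0)=(\xi,\beta)+E(\cdot)$, and $DE(\cdot)=E_0(\cdot)$. The term $E_0(\cdot)$ in \eqref{h3} is odd in $r$, so it is the vertical derivative of a function of the same size. We obtain
\begin{equation}\label{h4}
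D\xi_0+\phi_x=\sR_1,\qquad \phi_r=h\beta_0-\tfrac12u_r\xi_0,\qquad
\p_rD\beta_0+\p_x\bigl(\tfrac12u_r\beta_0-\xi_0\bigr)=\p_r\sR_2,
\end{equation}
where $\|\nu\sR_i\|$ is bounded by the right side of \eqref{gt}.

\emph{Step 3: symmetry.} Put $\psi=\phi_r$, $\gamma=u_r/(2h)$ and $\kappa=1-u_r^2/(4h)$. Then
\[
\beta_0=\psi/h+\gamma\xi_0,\qquad \tfrac12u_r\beta_0-\xi_0=\gamma\psi-\kappa\xi_0 .
\]
Insert these in the last equation of \eqref{h4}, and replace $D\xi_0$ by $\sR_1-\phi_x$. The two terms $\gamma\psi_x$ cancel. Integrate the result in $r$, and multiply the first equation by $\kappa$. For $V_0=(\xi_0,\psi)$, which takes values in $\sH$, this gives $\mathcal M\p_tV_0+\mathcal K\p_xV_0=\sR_0$, where
\[
\mathcal M=\begin{pmatrix}\kappa&0\\0&\cP h^{-1}\end{pmatrix},\qquad
\mathcal K=\begin{pmatrix}\kappa u&\kappa\p_r^{-1}\\-\p_r^{-1}\kappa&\cP uh^{-1}-\p_r^{-1}\gamma_r\p_r^{-1}\end{pmatrix}.
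\]
The source $\sR_0$ obeys the same bound as $\sR_1,\sR_2$. Both operators are self-adjoint on $\sH$, and at $U=0$ they equal $1$ and $A_0$. Then $V=\mathcal M^{1/2}V_0$ and $\cA=\mathcal M^{-1/2}\mathcal K\mathcal M^{-1/2}$ satisfy \eqref{Veq}.

By construction, $\|\nu(V-(\xi,\beta))\|\lesssim\eps\|\nu\rho^2(\xi,\beta)\|+\sF_\nu$. Since $\eps$ is small, we may replace $(\xi,\beta)$ by $V$ on the right of this bound and of \eqref{gt}. This proves \eqref{Va}. Finally, $W$ is obtained from $\Lambda(\xi,\beta)+(\eta_\flat,u_\flat)$ by removing the mean of the second component. That mean is independent of $r$, so it lies in the second summand of $\cN$. This gives \eqref{Vb}, and Lemma~\ref{lem:half}(i) gives \eqref{Vc}.
\end{proof}

Energy identities for \eqref{Veq} are valid at this regularity, by mollification in $x$ and Friedrichs' lemma.

\subsection{Local theory for small data}

\begin{proposition}\label{prop:local}
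There are $s_0\ge20$ and $\eps_1>0$ with the following properties.
\begin{enumerate}[(i)]
\item Let $U$ have bounded derivatives of all orders on $[0,1]\times\R\times\T$, with $\|U\|_{C^{10}}\le\eps_1$. For $H^\infty$ data and source, $L_UW=F$ has a unique $H^\infty$ solution.
\item If $U_0\in X^\infty$ and $\|U_0\|_{H^{s_0}}\le\eps_1$, then \eqref{CL} has an $H^\infty$ solution on $[0,1]$. It satisfies $\|U(t)\|_{H^s}\le C_s\|U_0\|_{H^{s+s_0}}$ for every $s$.
\item A solution that is small in $C([0,\tau];X^{20})$ is the only solution in that space with its initial data.
\end{enumerate}
\end{proposition}

\begin{proof}
Subtracting the initial datum reduces the linear problem to zero data. Take $\rho=1$ and $\mu=e^{-t/1000}$. The $L^2$ identity for \eqref{Veq} gives $\|\mu V\|\lesssim\|\mu\sR\|$. By Proposition~\ref{prop:sym} and \eqref{lions2},
\begin{equation}\label{basic}
\|W\|_{\cN(\mu)}+\|\mu W\|_{L^2_tH^{-1}_xL^2_r}\lesssim\|L_UW\|_{\cN(\mu)}
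\end{equation}
on time intervals of any length.

Let $s\in\mathbb Z$. The commutator of $L_U$ and $\la\p_x\ra^s$ is $-s(\p_xA)\la\p_x\ra^s$ plus an operator of order $s-1$ in $x$. Each of its terms contains a derivative of $A$. After the dilation $U\mapsto U(\delta t,\delta x)$, both parts are $O(\delta)$. For small $\delta$ they are absorbed in \eqref{basic}, by \eqref{module} and \eqref{sandwich} respectively. Undoing the dilation, we find on $[0,1]$
\begin{equation}\label{Hs}
\|W\|_{L^2_tH^{s-1}_x\sH}\le C(s,U)\|L_UW\|_{L^2_tH^s_x\sH}.
\end{equation}
The same proof applies to $\p_t+A\p_x$, and backward in time. By \eqref{ham}, $A_0L_U^*=-(\p_t+A\p_x)A_0$. Duality therefore produces a solution in $L^2_tH^{s-1}_x\sH^1$ for every source in $L^2_tH^s_x\sH^1$. By \eqref{Hs}, it is unique and independent of large $s$.

To obtain tame bounds, commute with $\p_x^s$, $s\ge1$. Apart from $s(\p_xA)\p_x^sW$, the commutator consists of the terms $\p_x^iA\,\p_x^{s+1-i}W$ with $i\ge2$. By interpolation, they are bounded in $L^2$ by a constant times
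\[
\|\p_x^2A\|_{L^\infty}\|W\|_{H^{s-1}_x}+\|\p_x^{s+1}A\|_{L^\infty}\|W\|_{L^2}.
\]
The first term is absorbed after a dilation depending only on $s$. Hence
\[
\|W\|_{L^2_tH^{s-1}_x\sH}\le C_s\bigl(\|F\|_{L^2_tH^s_x\sH}+\|U\|_{C^{s+4}}\|F\|_{L^2_tH^1_x\sH}\bigr).
\]
By \eqref{A}, the operator $A-u$ gains one vertical derivative. We may thus regard $L_UW=F$ as a transport equation for $D$. Its $L^2$ estimate and Moser's inequalities bound $\p_x^a\p_r^bW$ in terms of derivatives with smaller $b$ and no larger $a+b$. Time derivatives are read from the equation. This proves (i), with tame estimates in $H^s([0,1]\times\R\times\T)$ and a fixed loss of derivatives. The solution depends continuously on $U$, by the same estimates applied to differences.

We now use the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. It states that a smooth tame map between tame Fr\'echet spaces has a smooth tame local inverse, provided its differentials have a continuous tame family of inverses on an open set. Apply it at $0$ to
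\[
U\longmapsto\bigl(\p_tU+\p_x\cF(U),\ U|_{t=0}\bigr)
\]
on the $H^\infty$ spaces. A neighborhood of $0$ contains a ball for some norm $H^{s_0}$, which gives existence in (ii). The stated bound follows by integrating the tame estimate for the differential of the inverse along the segment from $0$ to $U_0$.

For (iii), let $W$ be the difference of two solutions. Then $L_UW$ is at least quadratic in $W$. We use \eqref{Hs} with $s=1$, which needs only \eqref{bg}:
\[
\|W\|_{L^2_tL^2}\lesssim\bigl\|\,\|W\|_{H^4}^2\bigr\|_{L^2_t}\lesssim\|W\|_{L^\infty_tH^8}\|W\|_{L^2_tL^2}.
\]
Thus $W=0$ for a short time, and the claim follows by continuation.
\end{proof}

\subsection{Local energy near separated waves}

Let $K$ be a large integer. From now on, the constants in $\lesssim$ may depend on $K$, while the exponents $C$ may not. We assume that $T$ is large and $\eps$ is small, both in terms of $K$. Set
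\[
T_+=T^{3/2},\qquad J=T^{1/1000},\qquad R=T^{3/4}.
\]
Sums over $m$ run over $0<|m|\le J$. For $t\ge T-1$, the \emph{windows} $|y_m|\le6R$ are far apart, since $R\ll T/J^2$. For $k\in\{0,8K\}$, define
\begin{gather*}
\rho_m=\frac{|m|^{-24K}\la y_m\ra^{-1}}{1+e^{(\la y_m\ra-R)/1000}},\qquad
\rho_\infty=T^{-1}\la t/T\ra^{-k},\qquad \rho^2=\rho_\infty^2+\sum_m\rho_m^2,\\
\varpi=\Bigl(1+\frac{t^2+x^2}{T^2}\Bigr)^{k/2}.
\end{gather*}
For $|y_m|\ge\frac32R$, the weight $\rho_m$ is smaller than any power of $T^{-1}$.

\begin{proposition}\label{prop:LE}
Let $T\le t_0<\tau\le T_++2$, and assume \eqref{bg} with this $\rho$. If $\varpi W\in L^2$ and $W=0$ for $t\le t_0$, then
\begin{equation}\label{LE}
\|W\|_{\cN(\varpi\rho)}\lesssim\|L_UW\|_{\cN(\varpi/\rho)}+\Bigl(\sum_m m^2\|\varpi\rho_m\la e_m,W\ra\|_{-1/2}^2\Bigr)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $V$ from Proposition~\ref{prop:sym} with $\mu=\varpi/\rho$. Write $\sF=\|L_UW\|_{\cN(\mu)}$ and $Y=\|\varpi\rho V\|$. By \eqref{Vb}, it suffices to bound $Y$. For $|c|\le2$, let
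\[
Q(t,x,c)=\Bigl(1+\frac{(x-ct)^2}{T^2}\Bigr)^k\Bigl(1-\frac1{100}\sum_m\frac{c-c_m}{m^2}\arctan y_m\Bigr).
\]
The second factor lies between $\frac12$ and $\frac32$. The first is annihilated by $\p_t+c\p_x$. Hence
\[
(\p_t+c\p_x)Q=-\sum_mQ_m,\qquad Q_m=\frac1{100}\Bigl(1+\frac{(x-ct)^2}{T^2}\Bigr)^k\frac{(c-c_m)^2}{m^2\la y_m\ra^2}.
\]
These functions are polynomials in $c$, so we may substitute $c=\cA(t,x)$. Derivatives falling on $\cA$ produce errors $O(\eps\rho^2\varpi^2)$. Pairing \eqref{Veq} with $Q(\cA)V$ and using \eqref{Va}, we get
\begin{equation}\label{mor}
\sup_t\int\la Q(\cA)V,V\ra\,dx+\sum_m\iint\la Q_m(\cA)V,V\ra\,dx\,dt\lesssim\eps Y^2+\sF Y .
\end{equation}
Since $\rho_\infty^2\varpi^2\lesssim T^{-2}Q$ and $\tau\le2T^{3/2}$, the first term controls $\|\varpi\rho_\infty V\|^2$. It therefore also controls the contribution of $\rho_m$ to $Y^2$ in the regions $|y_m|\ge2R$.

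Let $|y_m|\le2R$. Denote by $g_m\simeq m^{-2}$ the distance from $c_m$ to the rest of the spectrum of $A_0$. Let $\Pi$ be the spectral projection of $\cA$ on $|c-c_m|\ge g_m/4$. For such $c$ we have $|x-ct|\ge g_mt/8$, and so
\[
Q_m\gtrsim|m|^{-4k-6}\la y_m\ra^{-2}\varpi^2\gtrsim\rho_m^2\varpi^2 .
\]
Also $\|\cA-A_0\|\le g_m/4$ in this region. Thus $V'=(1-\Pi)V$ satisfies $|(A_0-c_m)V'|_0\le\frac12g_m|V'|_0$. It follows that $|V|_0\lesssim|\Pi V|_0+|V_m|$, where $V_m=\la e_m,V\ra$. Together with \eqref{mor}, this gives
\begin{equation}\label{Y1}
Y^2\lesssim\eps Y^2+\sF Y+\sum_m\|\varpi\rho_mV_m\|^2 .
\end{equation}

It remains to compare $V_m$ with $\la e_m,W\ra$. Let $\nu=\varpi\rho_m$ and $T_m=\p_t+c_m\p_x$. Then $\sF_\nu\lesssim m^{-2}\sF$ and $|T_m\nu|\lesssim\nu/T$. Since $\p_x=m(T_m-\p_t)$, inequality \eqref{lions} gives
\[
\|\nu V_m\|\lesssim|m|\bigl(\|T_m(\nu V_m)\|_{-1}+\|\nu V_m\|_{-1}+\|\nu\Lambda_0^2V_m\|_{-1}\bigr).
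\]
The last two norms are bounded by $\|\nu\Lambda_0V_m\|_{-1/2}$, to which \eqref{Vc} applies. For the first norm we use $T_mV_m=\la e_m,\sR-(\cA-A_0)\p_xV\ra$. By \eqref{Va}, it is bounded by $\eps\|\nu\rho^2V\|+T^{-1}\|\nu V_m\|+\sF_\nu$. As $|m|\ll T$, we obtain
\[
\|\varpi\rho_mV_m\|\lesssim|m|\,\|\varpi\rho_m\la e_m,W\ra\|_{-1/2}+\eps^{1/2}|m|\,\|\varpi\rho_m\rho V\|+|m|^{-1}\sF .
\]
Square, sum over $m$, use $\sum_mm^2\rho_m^2\lesssim1$, and insert the result in \eqref{Y1}.
\end{proof}

\section{Proof of the main theorem}\label{sec:4}

Let $U$ be the solution with $H^\infty$ data. We assume that
\[
\|U(0)\|_{H^N}+\|\la x\ra^NU(0)\|_{L^2}\le\eps,
\]
where $N=n+s_0+2$, $n=5000K$ and $K\ge100s_0$. Put $n_1=n/2+40$.

\subsection{Wave trains and the induction step}

A \emph{train at time $T$} is a family $f=(f_m)_{0<|m|\le J}$ of smooth functions supported in $|y|\le R$, such that
\begin{equation}\label{train}
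|\p_y^af_m(y)|\le(1-T^{-1})\,\eps|m|^{-96K}\la y\ra^{-2}\qquad(a\le n_1).
\end{equation}
By \eqref{degenerate} and the disjointness of the windows,
\[
U^f=\sum_m\Phi_m(f_m(y_m))
\]
is an exact solution of \eqref{CL} for $t\ge T-1$.

Let $\zeta_0(t)$ be a cutoff equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Define
\begin{align*}
\|W\|_{j,J}&=\sum_{a+b\le j}J^{-b}\|\p_x^a\p_r^bW\|_{L^2(\R\times\T)},\\
\cE(t)&=\|U(t)\|_{n-1,J}+\sum_{a+b=n,\ b\ge1}J^{-b}\|\p_x^a\p_r^bU(t)\|_{L^2},\\
\cX(\tau)&=\sum_{a\le n}\Bigl(\|\zeta_0\p_x^aU_x\|_{\cN(1)}+\|\p_x^aU\|_{L^2(0<t<\tau)}\Bigr).
\end{align*}
In the last line, $\cN$ is built from the flow of $U$ on $t<\tau$. For a constant $\sd$, let $(\mathrm H_T)$ be the following statement. The solution is smooth on $[0,T+2]$, with $\|U\|_{H^{s_0}}\le\eps^{1/2}$ there, and there is a train $f$ at time $T$ such that
\begin{equation}\label{HT}
\|U(T)-U^f(T)\|_{L^2}\le\eps T^{-K},\qquad \cX(T+2)+\cE(T)+\sum_m\|f_m\|_{H^{n-1}}\le\eps T^{\sd}.
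\end{equation}

\begin{proposition}\label{prop:step}
There is an absolute constant $\sd$ with the following property. If $K$ is large enough, $T\ge T_0(K)$ and $\eps\le\eps(K)$, then $(\mathrm H_T)$ implies $(\mathrm H_{T_+})$. The new train $f^+$ satisfies $\|f_m^+-f_m\|_{H^{n_1+1}}\le\eps T^{-2K/5}$, where $f_m=0$ for $|m|>J$. Moreover, on $[T,T_++2]$,
\begin{equation}\label{B}
\|U-U^f\|_{L^2}\le\eps T^{-9K/10},\qquad\|U-U^f\|_{n_1,J}\le\eps T^{-2K/5}.
\end{equation}
\end{proposition}

We argue by continuity. In the next subsection, we assume $(\mathrm H_T)$, and we assume that \eqref{B} holds on $[T,\tau]$ for some $\tau\le T_++2$.

Call a derivative \emph{low} if it has the form $\p_{t,x,r}^\alpha\p_x^a(J^{-1}\p_r)^b$, with $|\alpha|\le15$ and $a+b\le n/2+2$. Take $k=0$ in the definition of $\rho$, so that $\rho\ge T^{-1}$. By \eqref{B}, Sobolev embedding, the equation, and \eqref{train}, every low derivative $\p$ satisfies
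\begin{equation}\label{low}
\begin{gathered}
|\p(U-U^f)|\lesssim\eps T^{-K/3},\qquad|\p U|\lesssim\eps\rho^2,\\
|\p U|\lesssim\eps|m|^{-24K}\rho^2\quad\text{in the $m$-th window}.
\end{gathered}
\end{equation}
In particular, Lemma~\ref{lem:spec} applies in each window.

Fix $\chi\in C_c^\infty(-3,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$. Put $\chi_m=\chi(y_m/R)$. For a function $W$ and a background $U$, we split off the waves as in \cite{Jo}:
\begin{equation}\label{split}
\omega_m=\ell_m(U)W,\qquad G=W-\sum_m\chi_m\omega_m\se_m(U),\qquad Y_m=(\p_t+\lambda_m\p_x)U .
\end{equation}
On the $m$-th window, $(A-\lambda_m)W=(A-\lambda_m)G$. Using $\ell_mA=\lambda_m\ell_m$ and $A\se_m=\lambda_m\se_m$, we compute
\begin{align}
\p_t(\chi_m\omega_m)+\p_x(\lambda_m\chi_m\omega_m)&=S_m,\label{omega}\\
L_UG&=L_UW-\sum_m\bigl(S_m\se_m+\chi_m\omega_m\,d\se_m[Y_m]\bigr),\label{G}
\end{align}
where
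\[
S_m=\chi_m\bigl(\ell_mL_UW+d\ell_m[Y_m]W+d\ell_m[U_x](A-\lambda_m)G\bigr)+(\lambda_m-c_m)(\p_x\chi_m)\omega_m .
\]
Furthermore, $\ell_m(U)G=0$ where $\chi_m=1$. Thus
\begin{equation}\label{constraint}
\la e_m,G\ra=(\ell_m(0)-\ell_m(U))G\qquad\text{for }|y_m|\le2R .
\end{equation}

\subsection{High-order bounds}

\begin{lemma}\label{lem:hor}
$\cX(\tau)\lesssim\eps T^{\sd+C}$, where $C$ does not depend on $\sd$.
\end{lemma}

\begin{proof}
We may assume $\tau>T+2$. Use \eqref{split} with $W=U_x$. Then $L_UW=0$ and $Y_m=-(A-\lambda_m)G$. So, apart from the terms containing $\p_x\chi_m$, the right sides of \eqref{omega} and \eqref{G} are regular bilinear expressions in $(U_x,G)$.

When $U$ is replaced by $U^f$, both $G$ and $\lambda_m-c_m$ vanish. By \eqref{low}, their horizontal derivatives of order at most $n/2+2$ are $O(T^{C-K/3})$, and so are two further derivatives in $(t,x)$.

Let $\zeta(t)$ be a cutoff equal to $0$ for $t\le T+1$ and to $1$ for $t\ge T+\frac32$. Write $\cX=\cX(\tau)$, $\cX_0=\eps T^{\sd}$, and
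\[
\cG=\sum_{a\le n}\|\zeta\p_x^aG\|_{\cN(\rho)},\qquad\Omega=\sum_m\sum_{a\le n}\|\zeta\p_x^a(\chi_m\omega_m)\|_{-1/2}.
\]

We repeatedly expand by Leibniz' rule. Each resulting term is a regular multilinear expression carrying at most $n+1$ horizontal derivatives. At most one of its factors carries more than $n/2+1$ of them; we call that factor \emph{high}. In the $m$-th window, every derivative of a coefficient costs $|m|^C$. It also comes with a derivative of $U$, which is $O(\eps|m|^{-24K}\rho^2)$ unless it is high. The total cost is therefore at most $|m|^C$, with $C$ independent of $n$. We measure one factor in $\cN$, and treat the rest as an element of $\fS$ by \eqref{module}.

\emph{Step 1: the remainder $G$.} Apply $\zeta\p_x^a$ to \eqref{G}, with $a\le n$. The commutator with $L_U$ consists of $\zeta'\p_x^aG$ and the terms $\zeta\p_x^iA\,\p_x^{a+1-i}G$, $i\ge1$. We estimate the terms of $L_U(\zeta\p_x^aG)$ in $\cN(1/\rho)$. They fall into four groups.
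\begin{enumerate}[(a)]
\item Terms containing $G$ in which no derivative of $U$ is high. At least one derivative of $U$ is present, so the coefficient is $O(\eps\rho^2)$ in $\fS$. These terms contribute $\eps\cG$.
\item Terms containing $G$ and a high derivative of $U$. The factor containing $G$ is then $O(T^{C-K/3})$. These terms contribute $T^{C-K/3}\cX$.
\item Terms coming from $(\lambda_m-c_m)\p_x\chi_m$. They are at least quadratic in $U$, and $U^f=0$ on their support. They also contribute $T^{C-K/3}\cX$.
\item The term $\zeta'\p_x^aG$, which contributes $T^C\cX_0$.
\end{enumerate}
The same expansion of \eqref{constraint} bounds the last term of \eqref{LE} by
\[
(\eps+T^{-1})\cG+T^{C-K/3}\cX .
\]
Here $T^{-1}\cG$ accounts for the region $|y_m|\ge\frac32R$. Proposition~\ref{prop:LE}, with $k=0$ and $t_0=T+1$, now yields
\begin{equation}\label{s1}
\cG\lesssim T^C\cX_0+T^{C-K/3}\cX .
\end{equation}

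\emph{Step 2: the amplitudes.} We drop the index $m$. By \eqref{omega}, the function $g=\zeta\p_x^a(\chi\omega)$ satisfies
\begin{equation}\label{tr}
\p_tg+\lambda\p_xg=\zeta\p_x^aS+\zeta'\p_x^a(\chi\omega)-\zeta\sum_{i\ge1}\binom{a+1}i\p_x^i\lambda\;\p_x^{a+1-i}(\chi\omega).
\end{equation}
We claim that the right side is bounded in $\|\cdot\|_{-1/2}$ by a constant times
\[
T^C(\cX_0+\cG+T^{-K/3}\cX).
\]
For the first two terms this follows as in Step 1. It also holds for $i\le n/2+1$, because $\p_x^i\lambda=O(T^{C-K/3})$.

For larger $i$, the factor $\p_x^{a+1-i}(\chi\omega)$ is bounded, and we must use the degeneracy. Write $U_x=\omega\se+G^\perp$, with $G^\perp=(1-P)G$. Substitute this each time a derivative falls on a function of $U$. Then $\p_x^i\lambda$ becomes a sum of multilinear terms in $\p_x^j\omega$ and $\p_x^jG^\perp$, with $j\le n$. The terms containing $G^\perp$ are estimated as in (a) and (b), at the cost of a factor $T^C$. The others have the form
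\[
\Gamma_l(U)\,\p_x^{j_1}\omega\cdots\p_x^{j_l}\omega,\qquad\Gamma_l=(\se\cdot\nabla_U)^l\lambda,\quad l\ge1 .
\]
By Lemma~\ref{lem:spec}, every $\Gamma_l$ vanishes on the curve $\Phi_m$. Hence $\Gamma_l(U)=O(|m|^{Cl}T^{-K/3})$ in $C^2_{t,x}$. All but one of the factors $\p_x^j\omega$ are $O(|m|^{C-24K})$. These terms therefore contribute $T^{C-K/3}\cX$, and the claim is proved.

Extend $\lambda$ outside the support of $\chi_m$ as $c_m+\chi(y_m/(2R))(\lambda-c_m)$. This speed differs from $c_m$ by $O(T^{-2})$ in $C^2$. Over the time interval considered, its characteristics are therefore straightened by a change of variables that is bounded in $C^2$, together with its inverse. Integrating \eqref{tr} in time costs a factor $T^{3/2}$ in $\|\cdot\|_{-1/2}$. Summing over $m$, we get
\begin{equation}\label{s2}
\Omega\lesssim T^C(\cX_0+\cG+T^{-K/3}\cX).
\end{equation}

\emph{Step 3: reconstruction.} Expand $\zeta\p_x^a(\chi_m\omega_m\se_m(U))$. If no derivative of $U$ in $\se_m(U)$ is high, the term is a derivative of $\chi_m\omega_m$ times a vector bounded in $\sH^2$. It lies in the second summand of $\cN$, and contributes $T^C\Omega$. Otherwise the amplitude factor is $O(\eps|m|^{C-24K})$, and the term contributes $\eps m^{-2}\cX$. Hence the $\cN$ part of $\cX$ is bounded by $\cX_0+T\cG+T^C\Omega+\eps\cX$.

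For the $L^2$ part with $1\le a\le n$, apply \eqref{lions} to $\zeta\p_x^aU$, using $\p_t\p_x^aU=-\p_x^a(AU_x)$. For $a=0$, use \eqref{cone}. Altogether,
\[
\cX\lesssim T^C(\cX_0+\cG+\Omega)+\eps\cX,
\]
where the factor in front of the last term contains no power of $T$. Now \eqref{s1} and \eqref{s2} give $\cX\lesssim T^C\cX_0+(\eps+T^{C-K/3})\cX$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:ver}
On $[T,\tau]$, we have $\cE(t)+\|U^f(t)\|_{n-1,J}\lesssim\eps T^{\sd+C}$, where $C$ does not depend on $\sd$.
\end{lemma}

\begin{proof}
The bound on $U^f$ follows from \eqref{HT}, the scaling of $\Phi_m$, and Moser's inequality. Horizontal derivatives of $U$ of order at most $n-1$ are bounded by integrating the equation in time and using Lemma~\ref{lem:hor}.

For $b\ge1$ and $a+b\le n$, let $(\hat\eta,\hat u)=J^{-b}\p_x^a\p_r^{b-1}(\eta,u)$. Summing over these pairs $(a,b)$, set
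\[
\mathfrak e=\sum\overline{\hat\eta_r^2/h+\hat u_r^2},\qquad \mathfrak h=\sum_{a\le n}|\p_x^aU|_0^2 .
\]
By \eqref{iso}, $D\eta_r+hu_x=0$ and $Du_r-\eta_x=-u_ru_x$. Differentiate these equations. Every commutator is a product of two derivatives of order between $1$ and $n$, carrying $b$ vertical derivatives in total. One of the two factors is low. By \eqref{low},
\[
|D\hat\eta_r+h\hat u_x|_0+|D\hat u_r-\hat\eta_x|_0\lesssim\eps\rho^2(\mathfrak e+\mathfrak h)^{1/2}.
\]
Since $\overline{\hat\eta_r\hat u_x-\hat u_r\hat\eta_x}=\p_x\overline{\hat\eta_r\hat u}$, it follows that
\[
\tfrac12\p_t\mathfrak e+\p_x\mathfrak j=O\bigl(\eps\rho^2(\mathfrak e+\mathfrak h)\bigr),\qquad
\mathfrak j=\sum\overline{\hat\eta_r\hat u}+O(\eps\rho^2\mathfrak e).
\]
Splitting $\hat u$ at the vertical frequency $20J$ gives $|\sum\overline{\hat\eta_r\hat u}|\le\mathfrak e/(4J)+O(\mathfrak h)$.

Multiply the energy identity by
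\[
\Theta=1+\frac1{100}\sum_m\frac{\operatorname{sgn}m}{m^2}\arctan y_m .
\]
Then $-\Theta_t=\frac1{100}\sum_m|m|^{-3}\la y_m\ra^{-2}$. Thus $|\Theta_x|\le-J\Theta_t$ and $\rho^2\lesssim-\Theta_t+T^{-2}$. The term $\frac12\Theta_t\mathfrak e$ absorbs the flux and the non-decaying errors, and we are left with
\[
\frac d{dt}\int\Theta\mathfrak e\,dx\lesssim T^{-2}\int\mathfrak e\,dx+\int\mathfrak h\,dx .
\]
Gronwall's inequality and Lemma~\ref{lem:hor} finish the proof.
\end{proof}

\subsection{Linearization at a wave train}

Let $\cY=H^{-2}(\R;\sH)$.

\begin{lemma}\label{lem:train}
Let $f$ be a train at time $T$. Let $W$ be an $H^\infty$ solution of $L_{U^f}W=F$ on $[T,\tau]$, where $\tau\le T_++2$, and put $W_0=W(T)$.
\begin{enumerate}[(i)]
\item $\sup_t\|W(t)\|_{\cY}\lesssim T^C(\|W_0\|_{H^1}+\|F\|_{L^2_{t,x,r}})$.
\item Suppose that $F=0$ and that $W_0$ is supported in $|x|\le6T$. Define $G$ by \eqref{split} with background $U^f$. Then
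\[
\sup_t\Bigl(\sum_{j\neq0}\bigl\|\la y_j/T\ra^{8K}\la e_j,G(t)\ra\bigr\|_{H^{-2}(\R)}^2\Bigr)^{1/2}\lesssim T^C\|W_0\|_{H^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $k=0$ in case (i) and $k=8K$ in case (ii). The background $U^f$ satisfies \eqref{bg} in both cases. In case (ii), $W$ has compact support in $x$. Indeed, outside a compact set the equation has constant coefficients and speeds at most $1$.

For this background, $Y_m=0$ and $\lambda_m=c_m$. Hence \eqref{G} is a closed equation for $G$:
\begin{equation}\label{Gclosed}
L_{U^f}G=BG+\Bigl(1-\sum_m\chi_mP_m\Bigr)F,\qquad B=-\sum_m\chi_m\se_m\,d\ell_m[U^f_x](A-c_m).
\end{equation}
The operator $B$ and its derivatives are $O(\eps\rho^2)$ in $\fS$.

Let $\psi(t)$ be a cutoff with $\psi(T)=1$ that vanishes for $t\ge T+1$. Apply Proposition~\ref{prop:LE} to $G-\psi G(T)$, extended by zero to $t<T$. The term $BG$ is absorbed by \eqref{module}. The last term of \eqref{LE} is absorbed by \eqref{constraint}. The terms containing $\psi$ cost only $T^C\|W_0\|_{H^1}$, because $\varpi/\rho\lesssim T$ on their support. With \eqref{lions2}, we obtain
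\begin{equation}\label{Gloc}
\|\varpi\rho G\|_{L^2_tH^{-1}_x\sH}\lesssim T^C\bigl(\|W_0\|_{H^1}+\|F\|_{L^2}\bigr).
\end{equation}

Now write \eqref{Gclosed} as a free equation,
\[
(\p_t+A_0\p_x)G=-\p_x((A-A_0)G)+BG+\Bigl(1-\sum_m\chi_mP_m\Bigr)F .
\]
By \eqref{Gloc}, the right side multiplied by $\varpi$ is bounded in $L^2_t\cY$. The free flow translates the $j$-th mode with speed $c_j$. It therefore commutes with the weights $\la y_j/T\ra^k$, which are $O(\varpi)$ uniformly in $j$. Duhamel's formula proves (ii), and also the bound on $G$ in (i). Finally, \eqref{omega} and \eqref{Gloc} bound each $\chi_m\omega_m$ in $L^\infty_tH^{-2}_x$. This gives (i).
\end{proof}

\subsection{Proofs of Proposition~\ref{prop:step} and Theorem~\ref{thm:main}}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $C_1$ be the larger of the exponents $C$ in Lemmas~\ref{lem:hor} and~\ref{lem:ver}, and set $\sd=2C_1+4$. Then
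\begin{equation}\label{dchoice}
T^{\sd+C_1+1}=T^{-1}T_+^{\sd}.
\end{equation}
Since $\sd$ is absolute, we include it in $C$ from now on.

Let $W=U-U^f$. By Lemma~\ref{lem:ver}, $\|W\|_{n-1,J}\lesssim\eps T^C$ as long as \eqref{B} holds. Because $n=5000K$, interpolation with this bound has two consequences.
\begin{enumerate}[(a)]
\item If $\|W\|_{\cY}\lesssim\eps T^{-\gamma K+C}$ with $0<\gamma\le2$, then $\|W\|_{H^4}\lesssim\eps T^{-\gamma K+C}$.
\item If $\|W\|_{L^2}\le\eps T^{-9K/10}$, then $\|W\|_{n_1+1,J}\lesssim\eps T^{-0.44K+C}$.
\end{enumerate}
In particular, \eqref{HT} shows that \eqref{B} holds strictly at $t=T$.

\emph{Step 1: closing the continuity argument.} Since $U^f$ is an exact solution,
\[
L_{U^f}W=-\p_x\bigl(\cF(U)-\cF(U^f)-A(U^f)W\bigr).
\]
By (a) and \eqref{B}, the right side has $L^2$ norm $O(\eps T^{-9K/5+C})$. Let $W_{\rm lin}$ be the solution of $L_{U^f}W_{\rm lin}=0$ with $W_{\rm lin}(T)=\chi(x/(2T))W(T)$. It exists by Proposition~\ref{prop:local}(i). By \eqref{cone} and interpolation, the discarded part of $W(T)$ is $O(\eps T^{-2K})$ in $H^1$. Lemma~\ref{lem:train}(i) gives
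\begin{equation}\label{Wlin}
\|W_{\rm lin}\|_{\cY}\lesssim\eps T^{-K+C},\qquad\|W-W_{\rm lin}\|_{\cY}\lesssim\eps T^{-9K/5+C}.
\end{equation}
For large $K$ and $T$, (a) and (b) now improve both inequalities in \eqref{B}. By \eqref{B} and \eqref{train}, we also have $\|U\|_{H^{s_0}}\lesssim\eps$. So Proposition~\ref{prop:local}(ii) continues the solution beyond $\tau$. Hence \eqref{B} holds up to $T_++2$.

\emph{Step 2: the new train.} All functions are now evaluated at $t=T_+$. Let
\[
J_+=T^{3/2000},\qquad R_+=T^{9/8},\qquad \chi_j^+=\chi(3y_j/R_+)\quad(0<|j|\le J_+).
\]
These cutoffs have disjoint supports. For $|j|\le J$, the cutoff $\chi_j^+$ equals $1$ on the old $j$-th window. On the support of $\chi_j^+$, we have $U^f=\Phi_j(f_j(y_j))$.

Let $\varphi_j$ be the local inverse of the scalar function $a\mapsto\la e_j,\Phi_j(a)\ra$. By scaling, $\varphi_j(a)=j^{-1}\varphi_1(ja)$. Define
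\[
f_j^+(y_j)=\chi_j^+\varphi_j(\la e_j,U\ra),\qquad\text{so that}\qquad
f_j^+-f_j=\chi_j^+\bigl(\varphi_j(\la e_j,U\ra)-\varphi_j(\la e_j,U^f\ra)\bigr).
\]
Moser's inequality gives $\sum_j\|f_j^+\|_{H^{n-1}}\lesssim J_+\cE(T_+)$. Together with Lemmas~\ref{lem:hor} and~\ref{lem:ver} and \eqref{dchoice}, this proves the second inequality of \eqref{HT} at time $T_+$. Note that increasing $J$ only decreases $\cE$.

Next, $\|f_j^+-f_j\|_{L^2}\lesssim\eps T^{-9K/10}$. Interpolation as in (b) gives $\|f_j^+-f_j\|_{H^{n_1+1}}\le\eps T^{-2K/5}$. Since
\[
R_+^2J_+^{96K}T^{-2K/5}\le T^{-K/5}\ll T^{-1}-T_+^{-1},
\]
the family $f^+$ satisfies \eqref{train} at time $T_+$.

\emph{Step 3: the new error.} Let $W^+=U-U^{f^+}$. By Taylor's formula,
\[
W^+=\Pi W+O(J_+^C|W|_0^2),\qquad
\Pi=1-\sum_j\chi_j^+\frac{\Phi_j'(f_j)\,\la e_j,\cdot\ra}{\la e_j,\Phi_j'(f_j)\ra}.
\]
On the old $m$-th window, $\Pi$ annihilates $\Phi_m'(f_m)$, and hence also $\se_m(U^f)$. So $\Pi W_{\rm lin}=\Pi G$, where $G$ is associated with $W_{\rm lin}$ as in Lemma~\ref{lem:train}(ii). By \eqref{Wlin},
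\[
\|W^+\|_{\cY}\lesssim\|\Pi G\|_{\cY}+\eps T^{-9K/5+C}.
\]
Write $G_j=\la e_j,G\ra$. We have $(T/R_+)^{8K}=T^{-K}$. By Lemma~\ref{lem:train}(ii), the parts of the $G_j$ located in $|y_j|\ge R_+/2$ therefore have total size $O(\eps T^{-2K+C})$ in $\ell^2H^{-2}$. We split $\Pi G$ by means of the cutoffs $\chi(2y_m/R)$, $|m|\le J$.

On the support of the $m$-th cutoff, $|y_j|\ge R_+$ for every $j\ne m$. The remaining component $G_m$ is a bounded linear function of the others, by \eqref{constraint}. This region contributes $O(\eps T^{-2K+C})$.

Where none of these cutoffs equals $1$, we have $U^f=0$, and
\[
\Pi G=\sum_{|j|\le J_+}(1-\chi_j^+)G_je_j+\sum_{|j|>J_+}G_je_j .
\]
The first sum is again $O(\eps T^{-2K+C})$. In the second sum, $G_j=\la e_j,U\ra-\la e_j,W-W_{\rm lin}\ra$. The modes of $U$ above $J_+$ have size at most
\[
(J/J_+)^n\cE(T_+)\lesssim\eps T^{-5K/2+C}.
\]
Thus $\|W^+\|_{\cY}\lesssim\eps T^{-9K/5+C}$. Since $\|W^+\|_{H^{n-1}_x\sH}\lesssim\eps T^C$, interpolation gives
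\[
\|W^+\|_{L^2}\lesssim\eps T^{-9K/5+C}.
\]
For large $K$ and $T$, this is smaller than $\eps T^{-3K/2}=\eps T_+^{-K}$. This proves $(\mathrm H_{T_+})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The symmetry $(t,x,w)\mapsto(-t,-x,-w)$ reduces the proof to $t\ge0$. Fix $K\ge100\max(s,s_0)$ large enough for Proposition~\ref{prop:step}, and let $T_0=T_0(K)$.

Assume first that the data are in $H^\infty$. Equation \eqref{CL} is invariant under dilations of $(t,x)$. So Proposition~\ref{prop:local}(ii) gives a solution on $[0,T_0+2]$, of size $O(\eps_0)$ in $H^{n+2}$, with a constant depending on $T_0$. Thus $(\mathrm H_{T_0})$ holds with $f=0$ and with $\eps$ equal to a fixed multiple of $\eps_0$. If $\eps_*$ is small, Proposition~\ref{prop:step} applies successively at the times $T_i=T_0^{(3/2)^i}$. The solution is therefore global and smooth.

Let $f^i$ be the train at time $T_i$. Proposition~\ref{prop:step} gives
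\[
\sum_m|m|^{s+2}\|f_m^{i+1}-f_m^i\|_{H^{s+2}}+\sup_{[T_i,T_{i+1}]}\|U-U^{f^i}\|_{H^{s+2}}\lesssim\eps T_i^{-K/3}.
\]
Hence $f_m^i$ converges to a profile $a_m^+$, at the same rate, and $\|U(t)\|_{H^{s+2}}\lesssim\eps$ for all $t$. In Eulerian variables, $U^{f^i}$ is exactly the sum of the waves \eqref{wave} with profiles $f_m^i$. On $[T_i,T_{i+1}]$, we have $T_i^{-K/3}\le t^{-2K/9}\le t^{-s}$. This proves (i) and (ii) for smooth data, with one derivative to spare.

For general data, mollify. The bounds above are uniform, so a subsequence of the solutions and of the profiles converges to limits with the same bounds. The limit solution is bounded in $H^{s+1}$ and Lipschitz in time with values in $H^s$. It is unique by Proposition~\ref{prop:local}(iii).
\end{proof}

\section{The role of the hypotheses}\label{sec:5}

The degeneracy \eqref{degenerate} is destroyed by a small change of the stratification. The classical simple-wave argument then produces a singularity.

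\begin{proof}[Proof of Proposition~\ref{prop:shock}]
Let $U_*=(\kappa\sin r,0)$, so that $h=1+\kappa\cos r$. Write $\lambda=\lambda_1(U_*)$ and $\se=\se_1(U_*)=(\dot\eta,\dot q)$. By \eqref{A},
\[
h\dot u=\lambda\dot\eta_r,\qquad\lambda^2\dot u_{rr}+h\dot u=0 .
\]
Expanding in $\kappa$, we find, up to a positive factor,
\[
\dot u=\cos r+\kappa\bigl(\tfrac16\cos2r-\tfrac12\bigr)+O(\kappa^2).
\]
Differentiating the relation $\nabla^2\cH\,\se_1=\lambda_1A_0^{-1}\se_1$ in the direction $\se$ gives
\[
d\lambda_1[\se]\,\la A_0^{-1}\se,\se\ra=d^3\cH[\se,\se,\se]=3\,\overline{\dot\eta_r\dot u^2}=\frac3\lambda\,\overline{h\dot u^3}=-\frac{3\kappa}4+O(\kappa^2).
\]
Hence $d\lambda_1[\se]\ne0$ for small $\kappa\neq0$.

The construction of Lemma~\ref{lem:spec} also applies in the space of functions analytic in the strip $|\operatorname{Im}r|<1$ with $H^2$ boundary values. In that space, solve $\mathcal U'(a)=\se_1(\mathcal U(a))$ with $\mathcal U(0)=U_*$. Then $c(a)=\lambda_1(\mathcal U(a))$ is strictly monotone near $0$. Moreover, $U=\mathcal U(a(t,x))$ solves \eqref{CL} whenever $a_t+c(a)a_x=0$.

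Take $a(0,\cdot)$ small and nonconstant: compactly supported in case (i), and periodic and analytic in case (ii). In case (ii), take also $\kappa$ small. The function $c(a(0,\cdot))$ decreases somewhere, so $a_x$ blows up in finite time. At the wall, $\p_xv=\dot u|_{r=0}\,a_x$, and $\dot u|_{r=0}$ is close to $1$. Thus $\p_xv$ blows up.

This solution is the only smooth one with its data. On any compact interval before the blow-up time, a dilation makes it small in $C^{10}$. The proof of Proposition~\ref{prop:local}(iii) then applies, and it is unchanged when $x$ is periodic.
\end{proof}

\end{document}
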